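\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\pcal}{\mathcal{P}}
\newcommand{\wt}{\widetilde}
\newcommand{\ep}{\varepsilon}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\SU}{\operatorname{SU}}
\newtheorem{theo}{{\sc Theorem}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\title[Exact large deviation rates for simultaneous zeros]
{Exact large deviation rates for simultaneous zeros of random polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

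\begin{document}

\begin{abstract}
We study the $N^m$ common zeros of $m$ independent Gaussian polynomials of degree $N$ in $m$ complex variables. We prove upper and lower large deviation bounds whose rates are explicit Monge--Amp\`ere energies. The two rates agree at every measure with a continuous potential that touches the equilibrium potential from below along a hypersurface. This yields exact exponents in every dimension. The cost of crowding zeros into a subdomain is given by its Bedford--Taylor capacity, and we compute a hole probability for $\SU(m+1)$ systems. For systems weighted by their Mahler measure we obtain a complete large deviation principle, with the pluricomplex energy as rate. All of these results come from a sharp bound on negative moments of the resultant.
\end{abstract}

\maketitle

\section*{Introduction}

The zeros of a random polynomial of high degree tend to arrange themselves like charges on a conductor. For Kac polynomials this goes back to Hammersley \cite{Ha}. Shiffman and Zelditch \cite{SZ} proved it for Gaussian combinations of polynomials orthonormal on an analytic plane domain or on its boundary, and they raised the problem of several variables. Bloom and Shiffman \cite{BS} then showed that the common zeros of $m$ such polynomials on $\C^m$ follow, on average, the pluripotential equilibrium measure.

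In one variable the electrostatic picture is exact. Zeitouni and Zelditch \cite{ZZ} proved that the zeros resemble a given measure $\nu$ with probability about $e^{-N^2I(\nu)}$, where $I(\nu)$ combines the logarithmic energy of $\nu$ with the maximum of its potential. Our purpose is to find such an energy law for simultaneous zeros.

The proof in \cite{ZZ} starts from the joint density of the zeros. For $m\ge2$ there is no such density, since the $N^m$ points depend on only about $mN^m/m!$ parameters. Nor do the limits of the functions $\frac1N\log|f_j|$ determine the limit of the zeros, since intersection of currents is not weakly continuous. We shall use an inequality for the resultant in place of the joint density.

We identify the space $\pcal_N$ of polynomials of degree $\le N$ in $z\in\C^m$ with the forms of degree $N$ in $x=(x_0,\dots,x_m)$, and we put
$$D=\dim\pcal_N=\binom{N+m}m,\qquad \kappa=\frac2{m!},\qquad dd^c=\frac i\pi\partial\bar\partial .$$
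Let $\hcal$ be the set of continuous plurisubharmonic (psh) functions $u$ on $\C^{m+1}\setminus0$ with $u(\lambda x)=u(x)+\log|\lambda|$. We write $u(z)$ for $u(1,z)$. The difference of two elements of $\hcal$ is a function on $\CP^m$, and $\nu_u=(dd^cu)^m$ is a probability measure on $\CP^m$. A sequence of inner products on the spaces $\pcal_N$ is {\it of type} $u$ if, uniformly in $f\in\pcal_N$,
\begin{equation}\label{type}
\|f\|=e^{o(N)}\,\|f\|_u,\qquad \|f\|_u:=\sup_x|f(x)|e^{-Nu(x)}.
\end{equation}
Every $u\in\hcal$ is the type of some sequence, by John's ellipsoid theorem.

Throughout, we fix inner products of a type $V\in\hcal$. A Gaussian polynomial is $\sum a_\alpha p_\alpha$, where $\{p_\alpha\}$ is an orthonormal basis and the $a_\alpha$ are independent standard complex Gaussians. If $\tau$ is a Bernstein--Markov measure on a regular compact set $K\subset\C^m$, then $L^2(\tau)$ is of type $V_K$, the pluricomplex Green function. This covers the ensembles of \cite{SZ,BS}. The $\SU(m+1)$ ensemble is of type $\log|x|$.

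A system $f=(f_1,\dots,f_m)$ of independent Gaussian polynomials almost surely has $N^m$ simple zeros in $\C^m$. We consider the probability measure
$$\wt Z_f=\frac1{N^m}\sum_{f(z)=0}\delta_z ,$$
which converges to the equilibrium measure $\nu_V$.

The Monge--Amp\`ere energy is defined by $\ecal(\max_j\log|x_j|)=0$ and
\begin{equation}\label{energy}
\ecal(u)-\ecal(v)=\frac1{m+1}\sum_{j=0}^m\int(u-v)\,(dd^cu)^j\wedge(dd^cv)^{m-j}.
\end{equation}
For a probability measure $\nu$ on $\CP^m$ we set
\begin{align*}
\ecal^*(\nu)&=\sup_{u\in\hcal}\Big[\ecal(u)-\ecal(V)+\int(V-u)\,d\nu\Big],\\
U(\nu)&=\sup_{\rho\in\hcal}\int(\rho-V)\,d(\nu-\nu_V).
\end{align*}
The first is the pluricomplex energy of \cite{BBGZ}, and the second replaces the maximum of the potential. When $\ecal^*(\nu)<\infty$, there is a unique potential $u$ of finite energy with $\nu_u=\nu$ and $\sup(u-V)=0$ (see \S\ref{s-energy}). We define
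$$I(\nu)=\kappa\big(\ecal^*(\nu)+U(\nu)\big),\qquad J(\nu)=\kappa m\big(\ecal(V)-\ecal(u)\big),$$
with $J(\nu)=\infty$ if $\ecal^*(\nu)=\infty$. The functional $I$ is convex and lower semicontinuous for the weak topology.

\begin{theo}\label{main}
For inner products of any type $V\in\hcal$, the following hold.
\begin{enumerate}
\item[\rm i)] For each closed set $\mathcal C$ of probability measures on $\CP^m$,
$$\limsup_{N\to\infty}N^{-m-1}\log\PP(\wt Z_f\in\mathcal C)\le-\inf_{\mathcal C}I.$$
\item[\rm ii)] For each open set $\ocal$,
$$\liminf_{N\to\infty}N^{-m-1}\log\PP(\wt Z_f\in\ocal)\ge-\inf_{\ocal}J.$$
\item[\rm iii)] Suppose that $u\in\hcal$, $u\le V$, and that $u=V$ on an algebraic hypersurface, or more generally on the support of a nonzero closed positive $(1,1)$-current on $\CP^m$. Then
$$I(\nu_u)=J(\nu_u)=\frac{2}{(m-1)!}\big(\ecal(V)-\ecal(u)\big).$$
\end{enumerate}
\end{theo}

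In case (iii), the probability that $\wt Z_f$ is near $\nu_u$ is therefore $\exp(-N^{m+1}(J(\nu_u)+o(1)))$, where first $N\to\infty$ and then the neighborhood shrinks. This applies whenever the equilibrium potential is lowered on a bounded part of $\C^m$. For $m=1$ a hypersurface is a point, so (iii) applies to every continuous potential, and $J$ is the rate function of \cite{ZZ}.

We next turn to the setting of \cite{SZ}, where $V$ is the Green function of the closure of a domain $\Omega\subset\C^m$. We assume that $\Omega$ is bounded, that $\bar\Omega$ is regular and polynomially convex, and that $\Omega=\{r<0\}$ for a continuous psh function $r$ defined near $\bar\Omega$. Bounded convex domains qualify, as do smooth strictly pseudoconvex domains with polynomially convex closure.

Let $\acal$ be the set of psh functions $v\le0$ on $\Omega$ whose extension by $V$ outside $\Omega$ belongs to $\hcal$. We shall see that, for some $\delta>0$, it contains every continuous psh function with $\delta r\le v\le0$. For compact $F\subset\Omega$, let $v_F$ be the upper envelope of the negative psh functions on $\Omega$ that are $\le-1$ on $F$. The Bedford--Taylor capacity is $\Capa(F,\Omega)=\int_\Omega(dd^cv_F^*)^m$.

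\begin{theo}\label{interior}
Let $\Omega$ be as above and let $V=V_{\bar\Omega}$.
\begin{enumerate}
\item[\rm i)] Let $v\in\acal$. As $\ocal$ shrinks through the vague neighborhoods of $(dd^cv)^m$ in the measures on $\Omega$, both the upper and the lower limit of $N^{-m-1}\log\PP(\wt Z_f|_\Omega\in\ocal)$ tend to
$$-\frac{2m}{(m+1)!}\int_\Omega(-v)\,(dd^cv)^m .$$
\item[\rm ii)] Let $F$ be the closure of a nonempty open set $G\Subset\Omega$ with Lipschitz boundary. Put $t_0=\sup\{t:tv_F\in\acal\}$ and $p_0=t_0^m\Capa(F,\Omega)$. Then $p_0>0$, and for $0<p<p_0$,
$$\lim_{N\to\infty}\frac{\log\PP\big(f\text{ has at least }pN^m\text{ zeros in }F\big)}{N^{m+1}}
=-\frac{2m}{(m+1)!}\,\frac{p^{1+1/m}}{\Capa(F,\Omega)^{1/m}} .$$
Conditioned on this event, $\wt Z_f|_\Omega$ converges vaguely in probability to $p\,(dd^cv_F)^m/\Capa(F,\Omega)$, which is carried by $\partial G$.
\end{enumerate}
\end{theo}

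For example, let all the monomial coefficients of $f$ be independent standard Gaussians, so that $\Omega$ is the unit polydisc. If $F$ is the concentric polydisc of radius $R<1$, then $\Capa(F,\Omega)=(\log\frac1R)^{-m}$ and $p_0=1$. Thus for every $0<p<1$, a fraction $p$ of the zeros falls in $F$ with probability
$$R^{\frac{2m}{(m+1)!}\,p^{1+1/m}N^{m+1}(1+o(1))}.$$

Theorem \ref{main} also gives an exact hole probability in maximal codimension:

\begin{theo}\label{hole}
For $\SU(m+1)$ systems and $0<R\le1$,
\begin{multline*}
\lim_{N\to\infty}N^{-m-1}\log\PP\big(f\text{ has no zeros in }\{|z|>R\}\big)\\
=-\frac m{(m+1)!}\Big(\log\frac1{R^2}+1+\frac12+\dots+\frac1m\Big).
\end{multline*}
\end{theo}

The term $U$ in Theorem \ref{main} appears because the Gaussian measure controls the size of a system through a norm. It disappears if we control the size through the zeros themselves. Let $f^\infty$ be the system of leading forms of $f$, and for $u\in\hcal$ define the {\it height}
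\begin{equation}\label{height}
h_u(f)=\log|\Res(f^\infty)|+\sum_{f(z)=0}u(z),
\end{equation}
where $\Res$ is the resultant. For $m=1$ and $u=\log^+|z|$ this is the logarithm of the Mahler measure.

\begin{theo}\label{mahler}
The function $e^{-\kappa(N-1)h_V(f)}$ is integrable for the Gaussian law of $f$. Let $\PP^*$ be the probability measure with density proportional to it. Under $\PP^*$, the measures $\wt Z_f$ satisfy the full large deviation principle with speed $N^{m+1}$ and rate function $\kappa\,\ecal^*$.
\end{theo}

For $m=1$, the zeros under $\PP^*$ are essentially a Coulomb gas; compare the Mahler ensembles of \cite{CV,SY}. For general $m$, the pluricomplex energy is also the rate function found by Berman \cite{Be1} for the determinantal process attached to $\pcal_N$. The points of that process move freely, whereas ours are constrained to form a complete intersection.

The principal ingredient in all four theorems is the following inequality, which holds for every $N$ and for arbitrary inner products.

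\begin{theo}\label{res}
Let $f_0,\dots,f_m\in\pcal_N$ have monomial coefficient vectors $M_ja_j$, where the $M_j$ are invertible $D\times D$ matrices and the $a_j$ are independent standard complex Gaussian vectors. Then for $0<s<1/m!$,
$$\E\,|\Res(f_0,\dots,f_m)|^{-2s}\le\Gamma(1-m!\,s)^{(m+1)D}\prod_{j=0}^m
\left(\frac{\|M_j\|^{\,m!D-N^m}}{|\det M_j|^{m!}}\right)^{2s}.$$
\end{theo}

Here $\|M_j\|$ is the operator norm, and $m!D-N^m=O(N^{m-1})$. Scaling $f_0$ shows that the moment is infinite for $s\ge D/N^m$, so the range of $s$ is asymptotically optimal. This critical exponent is the source of the constant $\kappa=2/m!$.

We close by comparing these results with earlier work. In one variable, the principle of \cite{ZZ} was extended to non-Gaussian coefficients in \cite{BZ}. Exact hole and overcrowding exponents are found in \cite{PV,GN,DGW}. For the zero hypersurface of a single polynomial in several variables, Shiffman, Zelditch and Zrebiec \cite{SZZ} established the speed $N^{m+1}$, and Zhu \cite{Zh} computed hole exponents for polydiscs. For simultaneous zeros, almost sure convergence is proved in \cite{DS,Sh}, deviation bounds exponential in $N$ in \cite{DS}, and a central limit theorem in \cite{Gu}; see also the survey \cite{MV}. We know of no earlier determination of a large deviation exponent for simultaneous zeros when $m\ge2$.

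Our proof of Theorem \ref{res} combines Berndtsson's complex Pr\'ekopa theorem \cite{Bn} with the description of the extreme terms of the resultant by Kapranov, Sturmfels and Zelevinsky \cite{KSZ}. It is a quantitative form of the semicontinuity of singularity exponents \cite{DK}. Berndtsson's theorem has been applied to partition functions by Berman \cite{Be2}, and resultants are related to energies in \cite{DR,BB}.

We do not obtain a full large deviation principle for the unweighted Gaussian law. For $m\ge2$ there are measures with $I<J$ (see \S\ref{s-equal}), and we do not know the true rate at those measures. In particular, the exact hole exponent of a small ball remains open.

\section{Asymptotics of kernels, determinants and energies}

We collect here the known results that we use.

\subsection{Szeg\"o kernels and determinants}

Given an inner product on $\pcal_N$ with orthonormal basis $\{p_\alpha\}$, let $S_N(x)=\sum|p_\alpha(x)|^2$. Let $M_N$ be the matrix whose columns are the monomial coefficients of the $p_\alpha$. For inner products of type $u\in\hcal$,
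\begin{gather}
\frac1{2N}\log S_N-u\to0\quad\text{uniformly on }\CP^m,\label{szego}\\
\log|\det M_N|=\frac{N^{m+1}}{m!}\big(\ecal(u)+o(1)\big).\label{det}
\end{gather}
The first statement is the uniform version of the Siciak--Zaharjuta theorem; see \cite[\S3]{BS} and \cite{GZ1}. The second is the theorem of Berman and Boucksom \cite[Theorem A]{BB} on volumes of unit balls. The inner product that makes the monomials orthonormal is of type $\max_j\log|x_j|$; we call it the {\it torus} inner product. Comparing with it, we see that $\|M_N\|\le e^{CN}$.

Let $g_1,\dots,g_m$ be independent Gaussian polynomials for inner products of types $u_1,\dots,u_m$. The probabilistic Poincar\'e--Lelong formula \cite[\S2]{BS}, together with (\ref{szego}) and the Bedford--Taylor continuity theorem, gives
\begin{equation}\label{mean}
\E\,\wt Z_{(g_1,\dots,g_m)}\to dd^cu_1\wedge\dots\wedge dd^cu_m\quad\text{weakly}.
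\end{equation}

\subsection{Potentials of finite energy}\label{s-energy}

Every psh function $u$ on $\C^{m+1}$ with $u(\lambda x)=u(x)+\log|\lambda|$ is the decreasing limit of a sequence $u_k\in\hcal$, and one sets $\ecal(u)=\lim\ecal(u_k)$. We need the following facts from \cite{GZ2,BEGZ,BBGZ}.

\begin{itemize}
\item[(E1)] If $\ecal(u)>-\infty$, then $\nu_{u_k}$ converges weakly to a probability measure $\nu_u$, and $\int(V-u_k)\,d\nu_{u_k}\to\int(V-u)\,d\nu_u$.
\item[(E2)] We have $\ecal^*(\nu)<\infty$ if and only if $\nu=\nu_u$ for some $u$ of finite energy, and $u$ is then unique up to a constant. Moreover, a function $u$ of finite energy satisfies
$$\ecal^*(\nu)=\ecal(u)-\ecal(V)+\int(V-u)\,d\nu$$
if and only if $\nu=\nu_u$.
\end{itemize}

\subsection{The resultant}

The resultant of $m+1$ forms $f_j=\sum_\alpha a_{j\alpha}x^\alpha$ of degree $N$ is a polynomial with integer coefficients, homogeneous of degree $N^m$ in each form. Its modulus is symmetric in the forms. For (R1)--(R3) below, see \cite{Jo} and \cite[Chapters 8 and 13]{GKZ}. If $P$ is a polynomial and $w$ assigns an integer weight to each variable, then $P_w$ denotes the sum of the terms of highest weight.

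\begin{itemize}
\item[(R1)] If $\lambda$ is linear and $a_{j\alpha}$ has weight $\lambda(\alpha)$, then all terms of $\Res$ have the same weight.
\item[(R2)] (Poisson formula.) As a function of one form $g$, the resultant either vanishes identically or equals $\prod_{i=1}^{N^m}g(\zeta_i)$ for some $\zeta_i\in\C^{m+1}\setminus0$. If $f=(f_1,\dots,f_m)$ has no zeros at infinity, then
$$|\Res(g,f)|=|\Res(f^\infty)|^N\prod_{f(z)=0}|g(z)|.$$
\item[(R3)] \cite{KSZ} Let $T$ be a coherent triangulation of the simplex of exponents into lattice simplices of minimal volume. Then there is a weight $w$ such that $\Res_w$ is a nonzero multiple of
$$\prod_{\sigma\in T}\det(a_{j\alpha})_{0\le j\le m,\ \alpha\in\sigma},$$
where $\alpha$ runs over the vertices of $\sigma$.
\item[(R4)] \cite{So} The coefficients of $\Res$ have modulus at most $D^{(m+1)N^m}$.
\end{itemize}

\section{Negative moments of the resultant}

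We now prove Theorem \ref{res}. The plan is to degenerate the resultant to a single monomial in which no exponent exceeds $m!$.

\subsection{A degeneration inequality}

We use Berndtsson's theorem \cite{Bn} in the following form. If $\varphi(t,a)$ is psh on $\C\times\C^n$ and $\varphi(t,e^{i\theta}a)=\varphi(t,a)$ for all $\theta$, then $-\log\int_{\C^n}e^{-\varphi(t,a)}\,da$ is subharmonic in $t$.

\begin{lem}\label{degen}
Let $P\ne0$ be a homogeneous polynomial on $\C^n$, let $w\in\Z^n$, and let $a$ be a standard complex Gaussian vector. Then for $s>0$,
$$\E\,|P(a)|^{-2s}\le\E\,|P_w(a)|^{-2s}.$$
\end{lem}

\begin{proof}
Let $q$ be the weight of $P_w$, and put $P(t,a)=t^qP(t^{-w_1}a_1,\dots,t^{-w_n}a_n)$. This is a polynomial in $(t,a)$, homogeneous in $a$, with $P(1,a)=P(a)$ and $P(0,a)=P_w(a)$. For $\ep>0$, Berndtsson's theorem applies to
$$\varphi(t,a)=s\log\big(|P(t,a)|^2+\ep\big)+|a|^2 .$$
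Hence $\psi(t)=-\log\E\,(|P(t,a)|^2+\ep)^{-s}$ is subharmonic on $\C$. Rotating $t$ has the same effect on $|P(t,a)|$ as rotating the coordinates of $a$, which preserves the Gaussian law. Thus $\psi$ is radial, and so $\psi(0)\le\psi(1)$. The lemma follows by letting $\ep\to0$.
\end{proof}

\subsection{The torus ensemble}

\begin{lem}\label{monomial}
There are weights $w,w'$ such that
$$(\Res_w)_{w'}=c\prod_{j,\alpha}a_{j\alpha}^{k_{j\alpha}},\qquad |c|\ge1,\quad 0\le k_{j\alpha}\le m!,\quad\sum_\alpha k_{j\alpha}=N^m .$$
\end{lem}

\begin{proof}
In the coordinates $y_i=\alpha_1+\dots+\alpha_i$, the exponents are the lattice points of the simplex $\Delta=\{0\le y_1\le\dots\le y_m\le N\}$. The hyperplanes $y_i\in\Z$ and $y_i-y_l\in\Z$ cut $\R^m$ into the simplices of the Freudenthal triangulation. Each of these has minimal volume, and its vertices are
$$v_j(\sigma)=v_0+e_{\pi(1)}+\dots+e_{\pi(j)},\qquad 0\le j\le m,$$
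for some $v_0\in\Z^m$ and some permutation $\pi$. The facets of $\Delta$ lie on these hyperplanes, so we obtain a triangulation $T$ of $\Delta$ into $N^m$ simplices. It is coherent: the sum of the distances to the hyperplanes meeting $\Delta$ is convex, and its domains of linearity in $\Delta$ are the simplices of $T$.

Take $w$ from (R3), and let $w'$ give $a_{j\alpha}$ the weight $j\,(y_1+\dots+y_m)$. The sum of the coordinates increases strictly along $v_0(\sigma),\dots,v_m(\sigma)$. By the rearrangement inequality, the only term of highest weight in the determinant belonging to $\sigma$ is $\pm\prod_ja_{j,v_j(\sigma)}$. Therefore $(\Res_w)_{w'}$ is a monomial with exponents
$$k_{j\alpha}=\#\{\sigma\in T:v_j(\sigma)=\alpha\}.$$
A simplex is determined by $v_j(\sigma)$ and $\pi$, so $k_{j\alpha}\le m!$. Finally, $c$ is a nonzero coefficient of $\Res$, hence an integer.
\end{proof}

Since $\E|a|^{-2t}=\Gamma(1-t)$ for $t<1$, two applications of Lemma \ref{degen} prove Theorem \ref{res} when each $M_j$ is the identity.

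\subsection{The general case}

Choose an integer linear function $\lambda$ that is injective on the exponents. The law of $f_j$, as well as $\|M_j\|$ and $|\det M_j|$, is unchanged when $M_j$ is multiplied on the right by a unitary matrix. So we may assume that $M_j$ is triangular, the coefficient of $x^\beta$ in $f_j$ being
$$c_{j\beta}\,a_{j\beta}+\big(\text{a combination of the }a_{j\alpha}\text{ with }\lambda(\alpha)<\lambda(\beta)\big).$$
Then $|c_{j\beta}|\le\|M_j\|$ and $\prod_\beta|c_{j\beta}|=|\det M_j|$.

Regard $\Res(f_0,\dots,f_m)$ as a homogeneous polynomial in the $a_{j\alpha}$, and give $a_{j\alpha}$ the weight $\lambda(\alpha)$. By (R1), its part of highest weight is the resultant of the forms $\sum_\alpha c_{j\alpha}a_{j\alpha}x^\alpha$. We apply Lemma \ref{degen} with this weight, and then with the weights $w$ and $w'$ of Lemma \ref{monomial}. This gives
$$\E\,|\Res|^{-2s}\le\prod_{j,\alpha}\Gamma(1-sk_{j\alpha})\,|c_{j\alpha}|^{-2sk_{j\alpha}} .$$
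As $\Gamma$ decreases on $(0,1]$, each Gamma factor is at most $\Gamma(1-m!\,s)$. Furthermore,
$$\prod_\alpha|c_{j\alpha}|^{-k_{j\alpha}}=|\det M_j|^{-m!}\prod_\alpha|c_{j\alpha}|^{m!-k_{j\alpha}}
\le\frac{\|M_j\|^{\,m!D-N^m}}{|\det M_j|^{m!}} .$$
This proves Theorem \ref{res}.\qed

\section{Proof of the large deviation bounds}

\subsection{Heights}

Heights carry the information about the zeros, since by (\ref{height})
\begin{equation}\label{diff}
h_u(f)-h_v(f)=N^m\int(u-v)\,d\wt Z_f .
\end{equation}
They are also averages of resultants. Let $g$ be Gaussian for an inner product of type $u$. Then $\E\log|g(x)|=\frac12\log S_N(x)-\frac\gamma2$, where $\gamma$ is Euler's constant. Hence (R2) and (\ref{szego}) give
\begin{equation}\label{avg}
\E_g\log|\Res(g,f)|=Nh_u(f)+o(N^{m+1}),
\end{equation}
uniformly over all $f$ without zeros at infinity.

For $\rho\in\hcal$ we introduce the random variables
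$$X_\rho(f)=(m+1)\ecal(V)+\int(\rho-V)\,d\nu_V-N^{-m}h_\rho(f),\qquad\eta=X_V .$$
By (\ref{diff}),
\begin{equation}\label{Xeta}
X_\rho=\eta-\int(\rho-V)\,d(\wt Z_f-\nu_V).
\end{equation}

\begin{prop}\label{typical}
For each $\rho\in\hcal$ we have, uniformly in $f$,
\begin{equation}\label{oneside}
X_\rho(f)\ge-\frac1N\sum_{j=1}^m\log\|f_j\|-o(1).
\end{equation}
Moreover $\E|X_\rho|\to0$, and $\wt Z_f\to\nu_V$ in probability.
\end{prop}

\begin{proof}
We first compute $\E\log|\Res(g_0,\dots,g_m)|$ for independent Gaussian polynomials. For the torus inner product it is $O(N^m\log N)$. Indeed, the upper bound follows from (R4), and the lower bound follows from Theorem \ref{res} and Jensen's inequality.

Now change the type of one polynomial from $u$ to $u'$, the others having types $u_1,\dots,u_m$. By (\ref{avg}), (\ref{diff}) and (\ref{mean}), the expectation changes by
$$N^{m+1}\Big(\int(u'-u)\,dd^cu_1\wedge\dots\wedge dd^cu_m+o(1)\Big).$$
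Starting from the torus inner product, change all $m+1$ types to $V$, one at a time, and then change the type of $g_0$ to $\rho$. By (\ref{energy}) we find
\begin{equation}\label{meanres}
N^{-m-1}\,\E\log|\Res(g_0,\dots,g_m)|\to(m+1)\ecal(V)+\int(\rho-V)\,d\nu_V .
\end{equation}
In view of (\ref{avg}), this says that $\E X_\rho\to0$.

Next, $|f_j(\zeta)|\le\|f_j\|\,S_N(\zeta)^{1/2}$ for every $\zeta$. By (R2), replacing a fixed $f_j$ by a Gaussian $g_j$ and averaging therefore lowers $\log|\Res|$ by at most $N^m(\log\|f_j\|+\gamma/2)$. We do this for $j=1,\dots,m$ and then average over $g_0$. With (\ref{avg}) and (\ref{meanres}), this gives (\ref{oneside}).

Since $\E\log^+\|f_j\|=O(\log N)$, the negative part of $X_\rho$ tends to $0$ in mean. As $\E X_\rho\to0$, we get $\E|X_\rho|\to0$. By (\ref{Xeta}), $\int(\rho-\rho')\,d(\wt Z_f-\nu_V)\to0$ in probability for all $\rho,\rho'\in\hcal$. Every smooth real function on $\CP^m$ is a multiple of such a difference $\rho-\rho'$, and the last assertion follows.
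\end{proof}

\subsection{The upper bound}

For $u,\rho\in\hcal$ define the continuous affine functions
$$\ell_u(\nu)=\ecal(u)-\ecal(V)+\int(V-u)\,d\nu,\qquad
\ell_{u,\rho}(\nu)=\ell_u(\nu)+\int(\rho-V)\,d(\nu-\nu_V).$$
Thus $\ecal^*=\sup\ell_u$ and $I=\kappa\sup\ell_{u,\rho}$. We abbreviate $b_N=\kappa(N-1)N^m$, so that $b_N\sim\kappa N^{m+1}$. The next estimate is our substitute for the joint density.

\begin{prop}\label{key}
For each $u\in\hcal$,
$$\E\exp\Big(b_N\big[\eta+\ell_u(\wt Z_f)\big]\Big)\le e^{o(N^{m+1})}.$$
\end{prop}

\begin{proof}
By (\ref{diff}),
$$\eta+\ell_u(\wt Z_f)=\ecal(u)+m\ecal(V)-N^{-m}h_u(f).$$
Let $g$ be Gaussian of type $u$ and independent of $f$. Choose $s$ so that $m!\,s=1-1/N$; then $2sN=\kappa(N-1)$. By (\ref{avg}) and Jensen's inequality in $g$,
$$\E\,e^{-\kappa(N-1)h_u(f)}\le e^{o(N^{m+1})}\,\E\,|\Res(g,f)|^{-2s}.$$
Now apply Theorem \ref{res}. Since $\Gamma(1/N)\le N$, the Gamma factors contribute $e^{O(N^m\log N)}$. The operator norms contribute $e^{O(N^m)}$. By (\ref{det}), the determinants contribute
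$$\exp\Big(-\kappa N^{m+1}\big(\ecal(u)+m\ecal(V)+o(1)\big)\Big),$$
which completes the proof.
\end{proof}

We can now prove Theorem \ref{main}(i). Since $\E e^{\|f_j\|^2/2}=2^D$, we have $\|f_j\|\le N^{m+1}$ for all $j$ outside an event of probability at most $m2^De^{-N^{2m+2}/2}$. That event is negligible at speed $N^{m+1}$. On its complement, (\ref{Xeta}) and (\ref{oneside}) give
$$\ell_{u,\rho}(\wt Z_f)\le\eta+\ell_u(\wt Z_f)+o(1).$$
Hence, by Proposition \ref{key} and Markov's inequality,
$$\limsup N^{-m-1}\log\PP\big(\ell_{u,\rho}(\wt Z_f)>a\big)\le-\kappa a .$$
If $\kappa a<\inf_{\mathcal C}I$, then the open sets $\{\ell_{u,\rho}>a\}$ cover the compact set $\mathcal C$. Passing to a finite subcover proves (i).\qed

\subsection{The lower bound}

Here the usual change of measure suffices. For $u\in\hcal$ put
$$\eta(u)=(m+1)\big(\ecal(V)-\ecal(u)\big)-\int(V-u)\,d\nu_u .$$

\begin{prop}\label{lower}
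Let $u\in\hcal$ with $\max(u-V)<0$, let $\ocal$ be a neighborhood of $\nu_u$, and let $\ep>0$. Then
$$\liminf N^{-m-1}\log\PP\big(\wt Z_f\in\ocal,\ |\eta-\eta(u)|<\ep\big)\ge-\kappa m\big(\ecal(V)-\ecal(u)\big).$$
\end{prop}

\begin{proof}
Take inner products of type $u$, with norms $\|\cdot\|'$, matrices $M_N'$ and Gaussian law $\PP'$. Let $A$ be the event in the statement, intersected with $\{\max_j\|f_j\|'\le N^m\}$. Apply Proposition \ref{typical} to $\PP'$, with $u$ in place of $V$ and $V$ in place of $\rho$. It shows that $\wt Z_f\to\nu_u$ and $\eta\to\eta(u)$ in $\PP'$-probability. Thus $\PP'(A)\to1$.

By (\ref{type}) and the hypothesis on $u$, the norms $\|f_j\|$ are exponentially small on $A$. So on $A$, for large $N$,
$$\frac{d\PP}{d\PP'}=\left|\frac{\det M_N'}{\det M_N}\right|^{2m}\prod_{j=1}^me^{\|f_j\|'^{\,2}-\|f_j\|^2}
\ge e^{-m}\left|\frac{\det M_N'}{\det M_N}\right|^{2m}.$$
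The proposition now follows from (\ref{det}).
\end{proof}

To prove Theorem \ref{main}(ii), let $\nu=\nu_u\in\ocal$, where $u$ has finite energy and $\sup(u-V)=0$. Choose $u_k\in\hcal$ decreasing to $u$. Then $c_k=\max(u_k-V)\to0$, and $\nu_{u_k}\in\ocal$ for large $k$ by (E1). Apply Proposition \ref{lower} to $u_k-c_k-1/k$ and let $k\to\infty$.\qed

\subsection{Equality of the two rates}\label{s-equal}

Let $u\in\hcal$ with $\max(u-V)=0$, and put
$$\Theta=\sum_{j=0}^{m-1}(dd^cu)^j\wedge(dd^cV)^{m-1-j}.$$
Then $\nu_u-\nu_V=dd^c(u-V)\wedge\Theta$, and $\int(V-u)\,dd^cV\wedge\Theta=\eta(u)$ by (\ref{energy}). Integration by parts gives
$$\int(\rho-V)\,d(\nu_u-\nu_V)=\eta(u)-\int(V-u)\,dd^c\rho\wedge\Theta .$$
Adding $\ell_u(\nu_u)$, we obtain
\begin{equation}\label{gap}
\kappa\,\ell_{u,\rho}(\nu_u)=J(\nu_u)-\kappa\int(V-u)\,dd^c\rho\wedge\Theta .
\end{equation}
By (E2), $I(\nu_u)$ is the supremum of the left side over $\rho\in\hcal$. In particular, $I(\nu_u)\le J(\nu_u)$.

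Suppose now that $u=V$ on the support of a closed positive $(1,1)$-current $T$, normalized to have the class of a hyperplane. Choose $\rho_k\in\hcal$ decreasing to a potential of $T$. Since $u$ and $V$ are continuous, $dd^c\rho_k\wedge\Theta\to T\wedge\Theta$ weakly \cite[Chapter III, \S3]{De}. The limit is carried by the support of $T$, where the continuous function $V-u$ vanishes. Therefore
\begin{equation}\label{attain}
\kappa\,\ell_{u,\rho_k}(\nu_u)\to J(\nu_u),
\end{equation}
and Theorem \ref{main}(iii) follows.\qed

\begin{rem}
Let $m\ge2$ and $V=\log|x|$, and suppose that $u=V$ at only one point. No nonzero closed positive $(1,1)$-current is carried by a point. By compactness, the integral in (\ref{gap}) is then bounded away from zero, and so $I(\nu_u)<J(\nu_u)$.
\end{rem}

\subsection{Proof of Theorem \ref{mahler}}

The density of $\PP^*$ with respect to $\PP$ is $e^{b_N\eta}/\E e^{b_N\eta}$. The denominator is at most $e^{o(N^{m+1})}$, by Proposition \ref{key} with $u=V$. It is at least $e^{-o(N^{m+1})}$, since $\eta\to0$ in probability.

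Proposition \ref{key} now gives
$$\PP^*\big(\ell_u(\wt Z_f)>a\big)\le e^{-b_Na+o(N^{m+1})}.$$
The covering argument used above yields the upper bound for closed sets, with rate $\kappa\sup_u\ell_u=\kappa\,\ecal^*$.

For the lower bound, let $u\in\hcal$ and let $\ocal$ be a neighborhood of $\nu_u$. Subtracting a constant, we may assume that $\max(u-V)<0$. By Proposition \ref{lower},
\begin{align*}
\liminf N^{-m-1}\log\PP^*(\wt Z_f\in\ocal)&\ge\kappa\,\eta(u)-\kappa m\big(\ecal(V)-\ecal(u)\big)\\
&=-\kappa\,\ell_u(\nu_u)=-\kappa\,\ecal^*(\nu_u).
\end{align*}
By (E1) and (E2), every $\nu$ with $\ecal^*(\nu)<\infty$ is a limit of measures $\nu_{u_k}$ with $u_k\in\hcal$ and $\ecal^*(\nu_{u_k})\to\ecal^*(\nu)$. This completes the proof.\qed

\section{Overcrowding and hole probabilities}

\subsection{Zeros inside a domain}

We prove Theorem \ref{interior}, beginning with the class $\acal$. Recall that $V=0$ on $\bar\Omega$ and $V>0$ elsewhere. Choose a neighborhood $W$ of $\bar\Omega$, relatively compact in the domain of $r$, and $\delta>0$ with $\delta r<V$ on $\partial W$. The function equal to $\max(\delta r,V)$ on $W$ and to $V$ elsewhere is psh, has logarithmic growth, and vanishes on $\bar\Omega$. It is therefore at most $V$, so $\delta r\le V$ on $W$.

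Let $v$ be continuous and psh on $\Omega$ with $\delta r\le v\le0$. Its extension by $V$ is continuous, and it dominates $\delta r$ on $W$ with equality on $\partial\Omega$. The sub-mean inequality thus holds at points of $\partial\Omega$, and $v\in\acal$. The same argument shows that if $v\in\acal$ and $v\le v'\le0$, with $v'$ continuous and psh, then $v'\in\acal$.

Now let $v\in\acal$, with extension $u$, and put $e(v)=\int_\Omega(-v)(dd^cv)^m$. Since $V-u$ vanishes off $\Omega$ and $dd^cV=0$ in $\Omega$, only one term of (\ref{energy}) survives:
$$\ecal(V)-\ecal(u)=\frac{e(v)}{m+1}.$$
Using $U\ge0$, we get for every probability measure $\nu$,
\begin{equation}\label{inside}
I(\nu)\ge\kappa\,\ell_u(\nu)=\kappa\Big(\int_\Omega(-v)\,d\nu-\frac{e(v)}{m+1}\Big),
\qquad J(\nu_u)=\frac{\kappa m}{m+1}\,e(v).
\end{equation}
As $v\to0$ at $\partial\Omega$, the integral $\int_\Omega(-v)\,d\nu$ is a vaguely continuous function of $\nu|_\Omega$. It equals $e(v)$ when $\nu|_\Omega=(dd^cv)^m$. Part (i) therefore follows from (\ref{inside}) and Theorem \ref{main}.

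For part (ii) we use the basic properties of relative extremal functions from \cite{BT} and \cite[Chapter 4]{Kl}. The set $G$ has positive lower density at each point of $F$, so a psh function that is $\le-1$ on $G$ is $\le-1$ on $F$. Consequently $v_F$ is continuous and $\Capa(G,\Omega)=\Capa(F,\Omega)=:\Lambda>0$. The measure $(dd^cv_F)^m$ is carried by $\partial G$, where $v_F=-1$. Also $v_F\ge r/c$, where $-c=\max_Fr<0$, and so $t_0>0$.

Let $t=(p/\Lambda)^{1/m}<t_0$. Take $v=tv_F\in\acal$, with extension $u$, so that $e(v)=t^{m+1}\Lambda=tp$. On the closed set $\mathcal C=\{\nu:\nu(F)\ge p\}$, (\ref{inside}) gives
\begin{equation}\label{crowd}
I(\nu)\ge\kappa\,\ell_u(\nu)\ge\frac{\kappa m}{m+1}\,tp=\frac{2m}{(m+1)!}\,\frac{p^{1+1/m}}{\Lambda^{1/m}} .
\end{equation}
This proves the upper bound.

For the lower bound, let $t<t'<t_0$. By inner regularity of the capacity, there is a finite union $F'\subset G$ of closed balls with $t'^{\,m}\Capa(F',\Omega)>p$. The function $t'v_{F'}$ is continuous and dominates $t'v_F$, so it lies in $\acal$. Its extension $u'$ satisfies
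$$\nu_{u'}(G)>p,\qquad J(\nu_{u'})\le\frac{\kappa m}{m+1}\,t'^{\,m+1}\Lambda .$$
Apply Theorem \ref{main}(ii) to the open set $\{\nu:\nu(G)>p\}$, and let $t'\to t$.

Finally, suppose that equality holds throughout (\ref{crowd}) for some $\nu\in\mathcal C$. Then $\ecal^*(\nu)=\ell_u(\nu)$, so $\nu=\nu_u$ by (E2). By compactness and lower semicontinuity, the infimum of $I$ over the part of $\mathcal C$ outside an open neighborhood of $\nu_u$ is strictly larger than the right side of (\ref{crowd}). Hence the conditional law of $\wt Z_f$ concentrates at $\nu_u$, whose restriction to $\Omega$ is $t^m(dd^cv_F)^m$.\qed

\subsection{The $\SU(m+1)$ ensemble}

We prove Theorem \ref{hole}. Here $V=\log|x|$. Write $x=(x_0,x')$ and let
$$u=\max\big(\log|x'|,\ \log|Rx_0|\big).$$
Since $R\le1$, we have $u\le V$, with equality on the hyperplane $x_0=0$. The measure $\nu_u$ is carried by the ball $B=\{|z|\le R\}$.

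The functions $\rho_k=\max(\log|x_0|,u-k)\in\hcal$ decrease to $\log|x_0|$, and $\rho_k-u$ is constant on $B$. So $\ell_{u,\rho_k}$ takes the same value at all probability measures on $B$. By (\ref{attain}), $I\ge J(\nu_u)$ on this closed set of measures. Theorem \ref{main}(i) thus bounds the upper limit in Theorem \ref{hole} by $-J(\nu_u)$.

For the lower bound we need forms $g=(g_1,\dots,g_m)$ of degree $N$ in $x'$ alone such that
\begin{equation}\label{forms}
N^{-C}|x'|^N\le|g(x')|\le N^C|x'|^N .
\end{equation}
Independent $\SU(m)$ forms will do. With probability tending to $1$, each is bounded by $N^m$ and has Lipschitz constant at most $N^{m+1}$ on the unit ball. Modulo scalars, the unit sphere has a $\delta$-net of $O(\delta^{-2(m-1)})$ points, and at each of them $g$ is a standard Gaussian vector in $\C^m$. The probability that $|g|\le2mN^{m+1}\delta$ somewhere on the net is $O(\delta^2N^{2m(m+1)})$. Taking $\delta=N^{-m(m+1)-1}$ gives (\ref{forms}).

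Fix such a $g$, let $\ep>0$, and consider the systems with
$$\|f_j-e^{-\ep N}g_j\|_u\le e^{-2\ep N},\qquad 1\le j\le m .$$
Off $B$ we have $e^{Nu}=|x'|^N$, so by (\ref{forms}) these systems have no zeros there once $N$ is large. Their norms $\|f_j\|$ are exponentially small. By (\ref{type}) and (\ref{det}), their probability is at least
$$\exp\Big(-\kappa m\big(\ecal(V)-\ecal(u)+2\ep+o(1)\big)N^{m+1}\Big).$$
Letting $\ep\to0$, we conclude that the limit in Theorem \ref{hole} exists and equals $-J(\nu_u)$.

It remains to evaluate $J(\nu_u)$. For $\alpha\in\mathbb N^m$ with $k=|\alpha|\le N$, the polynomials $R^{N-k}(k!/\alpha!)^{1/2}z^\alpha$ are orthonormal for an inner product of type $u$. Multiplying them by $R^{k-N}\binom Nk^{1/2}$ gives the orthonormal $\SU(m+1)$ basis. By (\ref{det}) and Stirling's formula,
\begin{align*}
J(\nu_u)&=\lim_{N\to\infty}\frac{m}{N^{m+1}}\sum_{k=0}^N\binom{k+m-1}{m-1}\Big[(N-k)\log\frac1{R^2}+\log\binom Nk\Big]\\
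&=\frac m{(m-1)!}\int_0^1y^{m-1}\Big[(1-y)\log\frac1{R^2}-y\log y-(1-y)\log(1-y)\Big]dy\\
&=\frac m{(m+1)!}\Big[\log\frac1{R^2}+\frac m{m+1}+\sum_{k=2}^{m+1}\frac1k\Big].
\end{align*}
The last two terms add up to $\sum_{k=1}^m1/k$, which proves Theorem \ref{hole}.\qed

\begin{rem}
Theorems \ref{main}--\ref{hole} hold with the same rates for many non-Gaussian laws. Suppose that the coefficients in an orthonormal basis are independent, that $\E e^{|a_\alpha|}\le A$, and that their densities on $\C$ are at most $A$ everywhere and at least $1/A$ on $\{|a|\le1/A\}$.

The event $\max|a_\alpha|>N^{m+2}$ is then negligible at speed $N^{m+1}$. Off this event, the law is at most $e^{O(N^m\log N)}$ times the Gaussian law with variance $N^{2m+4}$, which is again of type $V$. This gives the upper bounds. The lower bounds used only systems of exponentially small norm, where the density is at least $e^{-O(N^m)}$ times the Gaussian one.
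\end{rem}

\end{document}
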